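\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ds}{\Delta_\infty^s}
\newcommand{\dm}{\,\mathrm{d}\mu_s(\tau)}
\newcommand{\mm}{\mathsf{m}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Gradient regularity for $\Ds$]{Gradient regularity for the infinity fractional Laplacian}
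\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The operator $\Ds$, where $s\in(\frac12,1)$, governs the non-local Tug-of-War of Bjorland, Caffarelli and Figalli. It is the endpoint $p=\infty$ of the geometric fractional $p$-Laplacians. Its general solutions were known to be H\"older continuous with exponent $2s-1$.

We first show that they are locally Lipschitz, for every $s$ and in every dimension. Solutions in bounded convex domains with Lipschitz exterior data are moreover differentiable at every point.

Our main result is an interior $C^{1,\gamma}$ estimate in the plane, valid for every $s$, with bounded exterior data and bounded right hand side. It rests on a maximum principle for differences taken over four points.

Finally, using a recent Liouville theorem for a local equation, we obtain the same estimate in every dimension for $s$ close to $1$. An explicit solution shows that $\gamma$ cannot exceed $\frac{2s-1}{2s+1}$.
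\end{abstract}

\maketitle

\section{Introduction}

Let $s\in(\frac12,1)$. The infinity fractional Laplacian of \cite{BCF} is the one-dimensional fractional Laplacian taken along the gradient. If $u:\R^N\to\R$ is bounded, smooth near $x$, and $\nabla u(x)\ne0$, then:
\begin{equation}\label{op}
\Ds u(x)\doteq(2-2s)\int_0^\infty\frac{u(x+\tau e)+u(x-\tau e)-2u(x)}{\tau^{1+2s}}\,\mathrm{d}\tau,
\qquad e=\frac{\nabla u(x)}{|\nabla u(x)|}.
\end{equation}
It arises from a variant of the Tug-of-War game \cite{PSSW}, in which the players choose directions and a stable process chooses the length of the move. Replacing the line in (\ref{op}) by a double cone gives the geometric fractional $p$-Laplacian of \cite{BCF2}. For $p<\infty$, Lewicka \cite{Lew} constructed the corresponding game and proved that subsequences of its values converge to viscosity solutions. For $p=\infty$, mean value expansions are given in \cite{DEL} and the evolution problem is studied in \cite{DEJV}.

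When $p<\infty$ the kernel charges an open cone, and a regularity theory for such operators is developed in \cite{BCF2}. In (\ref{op}) the kernel lives on a single line, chosen by the solution itself. It is proved in \cite{BCF} that solutions with suitable data are H\"older continuous with exponent $2s-1$, and that their H\"older quotients vanish at small scales. Lipschitz continuity is obtained there for a monotone double obstacle problem. We know of no later improvement. In particular, it was not known whether a general solution has a gradient, although the gradient defines both the operator and the moves of the players.

Much more is known for the local operator $\Delta_\infty$. Solutions are Lipschitz and have linear blow-ups \cite{CEG,CE}, and they are everywhere differentiable \cite{ESm}. In the plane they are $C^1$ \cite{Sav}, $C^{1,\gamma}$ \cite{ESa}, and by a recent preprint $C^{1,1/3}$ \cite{Xu}. The preprint \cite{OAI} gives a $C^{1,\gamma}$ estimate in all dimensions. This theory starts from comparison with cones, and the planar results \cite{Sav,ESa} also use topological separation. Neither tool is available for (\ref{op}): cones are replaced by the cusps $|x|^{2s-1}$, and the game can jump across any curve.

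Our aim is to build the corresponding theory for $\Ds$. We use the weakest notion of viscosity solution, which imposes nothing on test functions with zero gradient (Definition \ref{def}). This is the notion used in \cite{Lew}, and it includes both notions discussed in \cite{BCF}. It has no comparison principle, and we use none.

\subsection{Lipschitz continuity and differentiability.}
Our first two results hold for all $N$ and all $s\in(\frac12,1)$.

\begin{theorem}\label{th_lip}
Let $u:\R^N\to\R$ be bounded, Borel, and satisfy $|\Ds u|\le M$ in $B_1$. Then:
$$\Lip(u;B_{1/2})\le C\big(\sup|u|+M\big),$$
where $C$ depends only on $s$ and stays bounded as $s\to1$.
\end{theorem}

\begin{theorem}\label{th_diff}
Let $u\in C(\R^N)$ be bounded and satisfy $\Ds u=0$ in an open set $\D$. Assume either that $\D$ is bounded and convex and $u$ is Lipschitz on $\R^N\setminus\D$, or that $u$ is Lipschitz on $\R^N$. Then $u$ is differentiable at every point of $\D$.
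\end{theorem}

Theorem \ref{th_lip} is proved by the doubling method of Ishii and Lions \cite{IL}, whose non-local version appears in \cite{BCCI}. Theorem \ref{th_diff} is the counterpart of the theorem of Evans and Smart \cite{ESm}, and we follow their plan of confining all nearby gradients to a ball. The mechanism here is non-local: an extremal gradient forces every blow-up to be linear on a whole line.

\subsection{H\"older continuity of the gradient.}
The main result is the following.

\begin{theorem}\label{th_main}
For every $N\ge3$ there is $s_N<1$ with the following property. Assume that either:
\begin{enumerate}[leftmargin=9mm]
\item[(i)] $N=2$ and $s\in(\frac12,1)$, or
\item[(ii)] $N\ge3$ and $s\in[s_N,1)$.
\end{enumerate}
Then every bounded, Borel $u:\R^N\to\R$ with $|\Ds u|\le M$ in $B_1$ satisfies:
$$\|u\|_{C^{1,\gamma}(B_{1/2})}\le C\big(\sup|u|+M\big).$$
The constants $\gamma>0$ and $C$ depend only on $s$ in case (i), and only on $N$ in case (ii).
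\end{theorem}

No continuity is required of the exterior data or of the right hand side. The exponent is limited by the following analogue of Aronsson's solution \cite{Ar}:
\begin{equation}\label{aronsson}
u(x)=|x_1|^{\frac{4s}{2s+1}}-|x_2|^{\frac{4s}{2s+1}}.
\end{equation}
This function solves $\Ds u=0$ in $\R^N$, so necessarily $\gamma\le\frac{2s-1}{2s+1}$.

We explain the idea behind (i). The proof in \cite{OAI} begins with a three-point estimate. At a maximum of a normalised second difference, the three points can be moved along their own gradients while the middle one remains the midpoint. Their distance is then proportional to $|1+\tau|$, which is linear near $\tau=0$. The operator (\ref{op}), however, also sees the times $\tau<-1$, after the points have crossed. As a result, this argument only reaches exponents below $2s-1$.

We use instead the four vertices of a parallelogram with sides $h,k$. At a maximum of the mixed difference, the gradients again preserve the shape. Near a plane in $\R^2$ only one component of $h$ and of $k$ matters, and along the motion the barrier $|h||k|^\beta$ becomes a multiple of:
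$$|1+\beta\tau|\,|1+\tau|^\beta.$$
For small $\beta$, the second factor gains a term of order $\beta$, because $\log|\tau|$ is strictly superharmonic away from $0$ when $2s>1$. The crossing in the first factor costs only $\beta^{2s}$. So for every $s>\frac12$ we have a barrier of homogeneity larger than $1$.

Part (ii) follows by compactness from the Liouville theorem of the preprint \cite{OAI}, quoted as Theorem \ref{th_oai}. Our other results do not depend on that preprint. We do not know whether the gradient is continuous when $N\ge3$ and $s<s_N$.

\subsection{Outline of the paper.}
Section \ref{sec_visc} contains the definition of solutions and the basic tools. Theorems \ref{th_lip} and \ref{th_diff} are proved in sections \ref{sec_lip} and \ref{sec_diff}. In section \ref{sec_sub} we prove the maximum principle for three-point and four-point differences. Parts (i) and (ii) of Theorem \ref{th_main} are proved in sections \ref{sec_plane} and \ref{sec_high}. The function (\ref{aronsson}) is treated in Appendix \ref{app}.

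\section{Viscosity solutions and integrals along lines}\label{sec_visc}

For $g:\R\to\R$, $u:\R^N\to\R$ and any vector $q\in\R^N$, we set:
$$\mathrm{d}\mu_s(\tau)\doteq\frac{2-2s}{\tau^{1+2s}}\,\mathrm{d}\tau,\qquad
\I[g]\doteq\int_0^\infty\big(g(\tau)+g(-\tau)-2g(0)\big)\dm,$$
$$\LL_qu(x)\doteq\I\big[\tau\mapsto u(x+\tau q)\big].$$
Then $\LL_{\lambda q}=|\lambda|^{2s}\LL_q$, and:
\begin{equation}\label{mu}
\int_0^t\tau^2\dm=t^{2-2s},\qquad\mu_s\big((t,\infty)\big)\le t^{-2s}.
\end{equation}
A Borel function $u$ is {\em admissible} if $\|u\|_\sigma\doteq\sup_x(1+|x|)^{-\sigma}|u(x)|$ is finite for some $\sigma\in[0,2s)$. A function $\phi$, of class $C^2$ near $x$, is an {\em upper test} for $u$ at $x$ if $u-\phi$ has a local maximum there. In this case $\LL_qu(x)\in[-\infty,\infty)$ is well defined for every $q$. Lower tests are defined symmetrically.

\begin{definition}\label{def}
Let $u$ be admissible, and continuous in an open set $\D$. We write $|\Ds u|\le M$ in $\D$ if, at every $x\in\D$ and with $q=\nabla\phi(x)$:
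$$\LL_qu(x)\ge-M|q|^{2s}\ \mbox{ for upper tests }\phi,\qquad
\LL_qu(x)\le M|q|^{2s}\ \mbox{ for lower tests }\phi.$$
When $M=0$ we write $\Ds u=0$.
\end{definition}

Both conditions are void when $q=0$. They follow from the usual formulation, where $u$ is replaced by $\phi$ on a small ball, by shrinking the ball and using monotone convergence.

\begin{lemma}\label{basic}
\begin{enumerate}[leftmargin=8mm]
\item[(i)] Let $|\Ds u|\le M$ in $\D$ and let $c_0,\ldots,c_n\ne0$. Assume that $\sum_ic_iu(x_i)-\Phi(x_0,\ldots,x_n)$ has a local maximum at a point of $\D^{n+1}$ near which $\Phi$ is $C^2$. Put $q_i=c_i^{-1}\nabla_{x_i}\Phi$ at this point. Then:
$$\I\Big[\tau\mapsto\sum_ic_iu(x_i+\tau q_i)\Big]\ge-M\sum_i|c_i||q_i|^{2s}.$$
If $u$ is $L$-Lipschitz in $\D$, then also $|q_i|\le L$.
\item[(ii)] If $|\Ds u|\le M$ in $B_R$ and $\tilde u=u$ in $B_{R+1}$, then $|\Ds\tilde u|\le M+C\|u-\tilde u\|_\sigma$ in $B_R$. The constant $C=C(s,\sigma,R)$ stays bounded as $s\to1$.
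\item[(iii)] Let continuous functions $w_j$ converge locally uniformly to $w$, with $\sup_j\|w_j\|_\sigma<\infty$ for some $\sigma<2s$. Let $a_j\to a$, $\delta_j\to\delta$, $\epsilon_j\to0$ and $R_j\to\infty$. Assume that every upper test $\phi$ for $w_j$ at $y\in B_{R_j}$ satisfies $\LL_qw_j(y)\ge-\epsilon_j|q|^{2s}$, where $q=a_j+\delta_j\nabla\phi(y)$. Then $\LL_{a+\delta\nabla\phi(y)}w(y)\ge0$ for every upper test $\phi$ for $w$ at any point $y$. The same holds for lower tests, with the signs reversed.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), freeze all the variables but $x_i$. This gives a test for $u$ with gradient $q_i$, upper if $c_i>0$ and lower if $c_i<0$. So each $c_i\LL_{q_i}u(x_i)$ is finite and at least $-M|c_i||q_i|^{2s}$, and we add these inequalities.

For (ii), note that $|\LL_e(u-\tilde u)(x)|\le2\|u-\tilde u\|_\sigma\int_1^\infty(1+R+\tau)^\sigma\dm$ when $|e|=1$ and $x\in B_R$.

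For (iii), add a quartic to $\phi$ to make the maximum strict. Then $\phi$ is an upper test for $w_j$ on a fixed ball, at points $y_j\to y$. The integrands in $\LL_qw_j(y_j)$ are bounded above by $C\min\{\tau^2,\tau^\sigma\}$ and converge pointwise, so Fatou's lemma applies.
\end{proof}

The barriers used in the paper come from the next computation.

\begin{lemma}\label{beta}
There is $\beta=\beta(s)\in(0,\frac{2s-1}{4})$ such that:
$$\I\big[\,|1+\tau|^\beta\big]<0\qquad\mbox{and}\qquad\I\big[\,|1+\beta\tau|\,|1+\tau|^\beta\big]<0.$$
\end{lemma}
\begin{proof}
Let $g_\beta$ be either function. We have $|g_\beta''|\le C\beta$ on $[-\frac12,\frac12]$, and for all $\tau\ne-1$:
$$|g_\beta(\tau)-1|\le C\beta(1+|\tau|)^{1+\beta}\big(1+\big|\log|1+\tau|\big|\big).$$
Since $2s>1$, dominated convergence gives $\beta^{-1}\I[g_\beta]\to\int_0^\infty\log|1-\tau^2|\dm$ as $\beta\to0$.

The function $\tau^{-2}\log|1-\tau^2|$ has the continuous primitive $(1-\frac1\tau)\log|1-\tau|-(1+\frac1\tau)\log(1+\tau)$, which vanishes at $0$ and at $\infty$. Therefore:
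$$\int_0^\infty\frac{\log|1-\tau^2|}{\tau^{1+2s}}\,\mathrm{d}\tau
=\int_0^\infty\frac{\log|1-\tau^2|}{\tau^2}\Big(\tau^{1-2s}-(\sqrt2)^{1-2s}\Big)\mathrm{d}\tau<0,$$
because the two factors in the last integrand have opposite signs.
\end{proof}

\section{The Lipschitz estimate}\label{sec_lip}

We compare $u$ along two nearly parallel lines. For short jumps the two points move in opposite directions, and for longer jumps they move together.

\begin{proof}[Proof of Theorem \ref{th_lip}]
{\bf 1.} After scaling and translation, it suffices to show $|u(x)-u(0)|\le L|x|$ when $|u|\le1$ and $|\Ds u|\le1$ in $B_2$. Put $\theta=s-\frac12$ and define:
$$\varphi(t)=t-\tfrac12t^{1+\theta}\ \mbox{ on }[0,1],\qquad\varphi=\tfrac12\ \mbox{ on }[1,\infty),\qquad
\varrho(x,y)=\frac{|x-y|}{1-|y|^2}.$$
The function $\varphi$ is concave and nondecreasing, with $\frac12\min\{t,1\}\le\varphi(t)\le t$. We claim that for $L$ large:
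$$u(x)-u(y)-L\varphi(\varrho(x,y))\le0\qquad\mbox{for all }x\in\R^N,\ y\in B_1.$$
Applied to $\pm u$ at $y=0$, this gives the result.

Where the left hand side is positive, we have $\varrho<4/L$. So, by the uniform continuity of $u$ on $\bar B_{3/2}$, a positive supremum is attained at some $(x,y)$ with $y\in B_1$ and $x\ne y$. Write:
$$r=|x-y|,\quad d=1-|y|^2,\quad\rho=\frac rd<\frac4L,\quad e=\frac{x-y}{r},\quad\bar e=e-2\rho y.$$
The resulting tests at $x$ and at $y$ have gradients that are positive multiples of $e$ and of $\bar e$. As $|\bar e|\le2$, we get:
\begin{equation}\label{lip1}
-5\le\LL_eu(x)-\LL_{\bar e}u(y)=\int_0^\infty A(\tau)\dm,
\end{equation}
where $A(\tau)$ is the difference of the two integrands.

\smallskip
{\bf 2.} For $|\tau|\le d/10$, the function $W(\tau)=(1-|y+\tau\bar e|^2)^{-1}$ is comparable to $1/d$, with $|W'|\le C/d^2$ and $|W''|\le C/d^3$. Put $\rho_\pm(\tau)=\varrho(x\pm\tau e,y+\tau\bar e)$. By maximality, for either sign:
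$$A(\tau)\le L\big(\varphi(\rho_\pm(\tau))+\varphi(\rho_\pm(-\tau))-2\varphi(\rho)\big).$$
We have $\rho_+(\tau)=r\,|e+2\tau y/d|\,W(\tau)$, so $|\rho_+''|\le C\rho/d^2$. Since $\varphi$ is concave and $L\rho<4$, this gives $A(\tau)\le C\tau^2/d^2$ for $\tau\le d/10$.

Next, $\rho_-=nW$ with $n(\tau)=|re-\tau(e+\bar e)|$. Let $|\tau|\le r/10$ and let $L$ be large. Then $n$ is comparable to $r$, with $-3\le n'\le-1$ and $|n''|\le C\rho^2/r$. Hence $\rho_-$ is comparable to $\rho$, with $|\rho_-'|\ge c/d$ and $|\rho_-''|\le C/d^2$. It follows that:
$$(\varphi\circ\rho_-)''\le\big(-c\theta\rho^{\theta-1}+C\big)d^{-2}.$$
For large $L$ we obtain $A(\tau)\le-c\theta L\rho^{\theta-1}\tau^2/d^2$ for $\tau\le r/10$.

For $\tau\ge d/10$ we use $A\le8$. By (\ref{mu}), inserting the three bounds in (\ref{lip1}) gives:
$$-5d^{2s}\le-c\theta L\rho^{\theta+1-2s}+C\le-c\theta L+C,$$
because $\theta+1-2s<0$. This is false for large $L$. The constants $c,C$ are absolute, so $L$ has the stated dependence on $s$.
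\end{proof}

Cutting $u$ off outside $B_2$ and using Lemma \ref{basic} (ii), we get:

\begin{corollary}\label{cor_lip}
If $|\Ds u|\le M$ in $B_1$ and $\sigma<2s$, then $\Lip(u;B_{1/2})\le C(s,\sigma)(\|u\|_\sigma+M)$.
\end{corollary}

We now reduce Theorem \ref{th_main} to a decay estimate. Define:
$$E_u(x,r)\doteq\min_{\ell\ \mathrm{affine}}\ \sup_{B_r(x)}|u-\ell|,$$
and let $a_u(x,r)$ be the gradient of a minimising $\ell$. Comparing two minimisers on the smaller ball gives:
\begin{equation}\label{slopes}
|a_u(x,r)-a_u(x',r')|\le\frac{E_u(x,r)+E_u(x',r')}{r}\qquad\mbox{when }B_r(x)\subset B_{r'}(x').
\end{equation}
Let $\U_s$ be the class of $1$-Lipschitz functions on $\R^N$ with $|\Ds u|\le1$ in $B_1$.

\begin{remark}\label{reduction}
To prove Theorem \ref{th_main}, it suffices to show that:
\begin{equation}\label{decay}
E_u(0,r)\le Cr^{1+\gamma}\qquad\mbox{for all }u\in\U_s,\ r>0.
\end{equation}
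Indeed, let $u$ be as in the theorem and $x_0\in B_{1/2}$. The function $u(x_0+\cdot/8)$ is Lipschitz in $\bar B_2$ by Theorem \ref{th_lip}. Compose it with the nearest point projection onto $\bar B_2$ and divide by $C(\sup|u|+M)$. By Lemma \ref{basic} (ii), the result is in $\U_s$. So $E_u(x_0,r)\le C(\sup|u|+M)r^{1+\gamma}$, and summing (\ref{slopes}) over dyadic radii gives the $C^{1,\gamma}$ bound.
\end{remark}

\section{Linear blow-ups and differentiability}\label{sec_diff}

We say that $u$ has {\em Lipschitz tails} at $x_0$ if, for every $p_0\ne0$ and $c>0$, there is $C$ such that:
\begin{equation}\label{tails}
\int_c^\infty|u(x+\tau q)-u(y+\tau p)|\dm\le C\big(|x-y|+|q-p|\big)
\end{equation}
for all $x,y$ near $x_0$ and all $p,q$ near $p_0$. Since $2s>1$, globally Lipschitz functions have this property.

\begin{theorem}\label{th_tails}
If $\Ds u=0$ near $x_0$ and $u$ has Lipschitz tails at $x_0$, then $u$ is differentiable at $x_0$.
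\end{theorem}

In section \ref{sec_plane} we will also need blow-downs, so we treat two cases together. Let $u(0)=0$ and assume one of the following:
\begin{enumerate}[leftmargin=9mm]
\item[(a)] $u$ is as in Theorem \ref{th_tails} with $x_0=0$, and $r_j\to0$;
\item[(b)] $u$ is Lipschitz on $\R^N$, $\Ds u=0$ in $\R^N$, and $r_j\to\infty$.
\end{enumerate}
Along a subsequence, $u_j\doteq u(r_j\cdot)/r_j$ converges locally uniformly to some $v$. For $b\in\R^N$, let $\Lambda(b)$ be the monotone limit of $\Lip(u-\langle b,\cdot\rangle;B_r)$, taken as $r\to0$ in case (a) and as $r\to\infty$ in case (b).

\begin{lemma}\label{line}
For every $b\in\R^N$ there is $p\in\R^N$ such that:
$$|p-b|=\Lambda(b)\qquad\mbox{and}\qquad v(\tau p)=\tau|p|^2\quad\mbox{for all }\tau\in\R.$$
\end{lemma}
\begin{proof}
{\bf 1.} Put $\tilde u_j=u_j-\langle b,\cdot\rangle$ and $K_j=\max\{r_j,1/r_j\}^{1/2}$. Let $\Lambda_j^+$ and $\Lambda_j^-$ be the Lipschitz constants of $\tilde u_j$ on $B_{K_j}$ and on $B_{1/K_j}$. Both tend to $\Lambda(b)$, so we can choose positive $\epsilon_j\to0$ with $(\Lambda_j^+)^2-(\Lambda_j^-)^2=o(\epsilon_j)$. Let $(x_j,y_j)$ maximise, over $\bar B_{K_j}\times\bar B_{K_j}$, the function:
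$$\Psi_j(x,y)=\frac{\tilde u_j(x)-\tilde u_j(y)}{\eta_j}-\frac{|x-y|^2}{2\eta_j^2}-\epsilon_j|x|^2.$$
Here $\eta_j\in(0,1/j)$ is chosen so small that the maximum is at least $\frac12(\Lambda_j^-)^2-2\epsilon_j/K_j^2$. To see that this is possible, take a point of differentiability $x\in B_{1/K_j}$ where $|\nabla\tilde u_j|$ is close to $\Lambda_j^-$, and $y=x-\eta_j\nabla\tilde u_j(x)$.

With $m_j=(x_j-y_j)/\eta_j$, the maximum is at most:
$$\tfrac12(\Lambda_j^+)^2-\tfrac12\big(|m_j|-\Lambda_j^+\big)^2-\epsilon_j|x_j|^2.$$
Hence $x_j,y_j\to0$ and $|m_j|\to\Lambda(b)$. The tests for $u_j$ at $y_j$ and at $x_j$ have the gradients:
$$p_j=b+m_j,\qquad q_j=p_j+2\eta_j\epsilon_jx_j.$$
Along a subsequence $p_j\to p$, with $|p-b|=\Lambda(b)$. If $p=0$ we are done, so assume $p\ne0$.

\smallskip
{\bf 2.} Define:
$$G_j(\tau)=\frac{u_j(x_j+\tau q_j)-u_j(y_j+\tau p_j)}{\eta_j},\qquad
S_j(\tau)=\Psi_j(x_j,y_j)-\Psi_j(x_j+\tau q_j,y_j+\tau p_j).$$
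Lemma \ref{basic} (i) gives $\I[G_j]\ge0$. Fix $T\ge1$. For $|\tau|\le T$ and large $j$, we have $S_j(\tau)\ge0$ and:
$$G_j(\tau)+G_j(-\tau)-2G_j(0)\le-S_j(\tau)-S_j(-\tau)+C\epsilon_j\tau^2.$$
In case (b), $|G_j(\tau)|\le C(1+|\tau|)$ for all $\tau$. In case (a) this bound holds for $|\tau|\le c/r_j$, and (\ref{tails}) gives $\int_{c/r_j}^\infty|G_j(\pm\tau)|\dm\le Cr_j^{2s-1}$. In both cases:
$$\limsup_{j\to\infty}\int_0^T\big(S_j(\tau)+S_j(-\tau)\big)\dm\le CT^{1-2s}.$$
As $T$ is arbitrary, $S_j\to0$ in $L^1_{loc}(\R)$.

\smallskip
{\bf 3.} Fix $\lambda\in\R$ and put $g_j(\tau)=u_j(y_j+\tau p_j)$. Comparing the maximum with the value of $\Psi_j$ at $(x_j+\tau q_j,\,y_j+(\tau+\lambda\eta_j)p_j)$ gives, locally uniformly in $\tau$:
$$S_j(\tau)\ge\Big(\lambda-\frac{\lambda^2}{2}\Big)|p_j|^2-\frac{g_j(\tau+\lambda\eta_j)-g_j(\tau)}{\eta_j}-o(1).$$
The integral of the difference quotient over $(t_1,t_2)$ equals $\lambda(g_j(t_2)-g_j(t_1))+O(\eta_j)$. In the limit we get:
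$$0\ge\lambda\Big((t_2-t_1)|p|^2-v(t_2p)+v(t_1p)\Big)-\frac{\lambda^2}{2}(t_2-t_1)|p|^2.$$
This holds for all $\lambda\in\R$, so the coefficient of $\lambda$ vanishes.
\end{proof}

The next step is the argument of Crandall and Evans \cite{CE}.

\begin{corollary}\label{linear}
We have $v=\langle a,\cdot\rangle$ for some $a$ with $|a|=\Lambda(0)$.
\end{corollary}
\begin{proof}
Let $a$ be the vector given by Lemma \ref{line} for $b=0$. Since $v$ is $|a|$-Lipschitz, we have $\big|v(x)-\tau|a|^2\big|\le|a||x-\tau a|$ for all $\tau$. Now let $\tau\to\pm\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_tails}]
Let $\langle a,\cdot\rangle$ and $\langle a',\cdot\rangle$ be two blow-ups at $x_0$, so that $|a|=|a'|$. Apply Lemma \ref{line} to the first one, with $b=a/2$. The resulting $p$ satisfies $\langle a,p\rangle=|p|^2$, and hence $\Lambda(a/2)=|p-a/2|=|a|/2$. By the definition of $\Lambda$, we then have $|a'-a/2|\le|a|/2$. Together with $|a'|=|a|$, this forces $a'=a$. So the blow-up is unique and linear.
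\end{proof}

\begin{proof}[Proof of Theorem \ref{th_diff}]
It remains to check (\ref{tails}) when $\D$ is bounded and convex.

{\bf 1.} Let $\beta$ be as in Lemma \ref{beta}. There is $A>0$ such that $|u(x)-u(z)|\le A|x-z|^\beta$ for all $z\in\partial\D$ and $x\notin\D$. The same bound holds for $x\in\D$. Otherwise $\pm(u-u(z))-A|\cdot-z|^\beta$ has a positive global maximum at a point of $\D$, and Definition \ref{def} contradicts the first inequality of Lemma \ref{beta}.

Let $d(x)=\dist(x,\partial\D)$ and let $z\in\partial\D$ be nearest to $x\in\D$. We apply Corollary \ref{cor_lip}, with $\sigma=\beta$, to the function $d(x)^{-\beta}\big(u(x+d(x)\,\cdot)-u(z)\big)$. It shows that the Lipschitz constant of $u$ near $x$ is at most $Cd(x)^{\beta-1}$.

\smallskip
{\bf 2.} Put $g=C(1+d^{\beta-1})$ in $\D$ and $g=C$ elsewhere. Every segment meets $\D$ in an interval. So, with $(x_\lambda,p_\lambda)=\lambda(x,q)+(1-\lambda)(y,p)$:
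$$|u(x+\tau q)-u(y+\tau p)|\le\big(|x-y|+\tau|q-p|\big)\int_0^1g(x_\lambda+\tau p_\lambda)\,\mathrm{d}\lambda.$$
The function $d$ is concave in $\D$. Hence $d(x_\lambda+\tau p_\lambda)\ge d(x_\lambda)(1-\tau/\tau_\lambda)$ until the exit time $\tau_\lambda$, which is uniformly bounded. Since $\beta>0$ and $2s>1$, the integrals $\int_c^\infty(1+\tau)g(x_\lambda+\tau p_\lambda)\dm$ are uniformly bounded. This gives (\ref{tails}).
\end{proof}

\section{A maximum principle for differences of blow-ups}\label{sec_sub}

In this section and the next, $\beta$ is as in Lemma \ref{beta}, and:
$$\alpha\doteq\frac\beta2<\frac{2s-1}{8},\qquad\omega(\rho)\doteq\rho^\alpha+\rho^{1+\alpha}.$$

\begin{lemma}\label{camp}
Let $w\in C(\R^N)$ satisfy $|w|\le2A$ in $B_1$, and $E_w(y,\rho)\le A\omega(\rho)$ for all $y\in B_R$ and $\rho>0$. Then, with $C=C(A,\alpha)$:
\begin{enumerate}[leftmargin=8mm]
\item[(i)] $\|w\|_{1+\alpha}\le C$;
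\item[(ii)] $|w(y+h)-w(y)|\le C(1+|y|)^\alpha|h|^\alpha$ for $y\in B_R$ and $|h|\le1$;
\item[(iii)] $|w(0)-w(h)-w(k)+w(h+k)|\le C\big(|h|^\alpha+|h||k|^\alpha\big)$ for $|h|\le|k|<R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y,y'\in B_R$, $\rho\le\rho'$ and $|y-y'|\le\rho'$. Summing (\ref{slopes}) over dyadic radii gives:
$$|a_w(y,\rho)-a_w(y',\rho')|\le C\big(\rho^{\alpha-1}+(\rho')^\alpha\big).$$
All three claims follow from this, from $|a_w(0,1)|\le C$, and from the bound $|w(y+h)-w(y)-\langle a_w(y,|h|),h\rangle|\le2A\omega(|h|)$.
\end{proof}

Consider $L$-Lipschitz functions $u_j$ on $\R^N$ with $|\Ds u_j|\le M$ in $B_2$. Assume that points $\bar x_j\in B_{1/2}$, radii $r_j\to0$ and numbers $\delta_j$ satisfy:
\begin{equation}\label{hyp}
r_j^\alpha\le\delta_j\le A,\qquad
E_{u_j}(z,\rho r_j)\le A\delta_jr_j\,\omega(\rho)\quad\mbox{for all }|z-\bar x_j|\le\sqrt{r_j},\ \rho>0.
\end{equation}
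Put $T_j\doteq r_j/\delta_j\le r_j^{1-\alpha}$. This is the time in which two lines, whose velocities differ by $\delta_j$, separate by $r_j$. With $\ell$ the best affine approximation of $u_j$ on $B_{r_j}(z)$, define:
$$w_j^z(y)\doteq\frac{(u_j-\ell)(z+r_jy)}{\delta_jr_j}.$$
For $|z-\bar x_j|\le\frac12\sqrt{r_j}$, Lemma \ref{camp} applies to $w_j^z$ with $R=\frac12r_j^{-1/2}$. Let $\W$ be the set of all locally uniform limits of subsequences of $w_j^{z_j}$, over all choices of centres with $|z_j-\bar x_j|/T_j$ bounded. The functions in $\W$ obey Lemma \ref{camp} with $R=\infty$. Since $r_j/T_j$ is bounded, $\W$ is invariant under translations, up to adding affine functions.

We use two differences $D_H$, each with a linear map $J$ on the space of its increments $H$:
\begin{equation*}
\begin{array}{lll}
\mbox{(three points)}&D_hw(z)=w(z+h)+w(z-h)-2w(z),&J\xi=\frac12\xi,\\[1mm]
\mbox{(four points)}&D_{(h,k)}w(z)=w(z)-w(z+h)-w(z+k)+w(z+h+k),&J(\xi_1,\xi_2)=(\xi_2,\xi_1).
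\end{array}
\end{equation*}
In both cases, the following function is continuous and admissible by Lemma \ref{camp}:
$$F(H)\doteq\sup_{w\in\W}D_Hw(0).$$

\begin{theorem}\label{th_sub}
If $\phi$ is an upper test for $F$ at $H_0$, then $\LL_{J\nabla\phi(H_0)}F(H_0)\ge0$.
\end{theorem}

For three points, the algebra in step 1 and the quadratic penalty in step 2 come from the local estimate in \cite[Section 2]{OAI}.

\begin{proof}
{\bf 1.} For a configuration $X=(x_0,x_1,x_2)$ or $X=(x_0,\ldots,x_3)$, define respectively:
$$(c_i)=(-2,1,1),\quad H(X)=\tfrac12(x_1-x_2);\qquad
(c_i)=(1,-1,-1,1),\quad H(X)=(x_3-x_2,\,x_3-x_1).$$
Put $\mm(X)=\sum_ic_ix_i$ and $z(X)=x_0-\mm(X)/c_0$. Then $(x_0,H,\mm)$ are linear coordinates on the space of configurations. Moving $x_0$ to $z(X)$ turns $\sum_ic_iu_j(x_i)$ into the difference $D_{H(X)}u_j(z(X))$, so:
\begin{equation}\label{close}
\Big|\sum_ic_iu_j(x_i)-D_{H(X)}u_j(z(X))\Big|\le L|\mm(X)|.
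\end{equation}
Given $\xi,p,\vartheta$, let $Q=(q_i)$, where $q_i=c_i^{-1}\nabla_{x_i}\big(\langle\xi,H(X)\rangle+\langle p,\mm(X)\rangle+\langle\vartheta,x_0\rangle\big)$. In the two cases:
$$Q=\big(p-\tfrac12\vartheta,\ p+\tfrac12\xi,\ p-\tfrac12\xi\big),\qquad
Q=\big(p+\vartheta,\ p+\xi_2,\ p+\xi_1,\ p+\xi_1+\xi_2\big).$$
Hence, whatever $p$ is:
\begin{equation}\label{algebra}
H(Q)=J\xi,\qquad\mm(Q)=\vartheta.
\end{equation}

\smallskip
{\bf 2.} We may assume that $\phi(H_0)=F(H_0)$, and that $\phi>F$ elsewhere in a closed ball $U$ centred at $H_0$. Fix a small $\epsilon>0$. Choose $w=\lim w_j^{z_j}\in\W$ with $D_{H_0}w(0)>F(H_0)-\epsilon$, and pass to the corresponding subsequence. We drop the index $j$ from $r,\delta,T$ and set:
$$\hat H=\frac{H(X)}{r},\qquad n=\frac{\mm(X)}{\delta r},\qquad\zeta=\frac{x_0-z_j}{T}.$$
Below, the constants $c,C$ are independent of $\epsilon$ and $j$, and the estimates hold for $j$ large depending on $\epsilon$. Over all $X$ with $\hat H\in U$, we maximise:
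$$\Psi_j(X)=\frac1{\delta r}\sum_ic_iu_j(x_i)-\phi(\hat H)-\frac{|n|^2}{2\epsilon}-\frac\epsilon2|\zeta|^2.$$
By (\ref{close}), the first term is at most $C/\delta+L|n|$, so the maximum is attained. The choice $(\hat H,n,\zeta)=(H_0,0,0)$ shows that it is at least $-\epsilon$. At a maximiser $X$ we thus have $\epsilon|\zeta|^2+|n|^2/\epsilon\le C/\delta$. Since $T/\sqrt\delta\le r^{1-3\alpha/2}$, this gives $|z(X)-\bar x_j|=o(\sqrt r)$.

Lemma \ref{camp} (i) now improves the bound on the first term to $C+L|n|$. So $n$, $\zeta$ and $|z(X)-\bar x_j|/T$ are bounded in $j$. Along a subsequence, $(\hat H,n,\zeta)\to(H_\epsilon,n_\epsilon,\zeta_\epsilon)$ and $w_j^{z(X)}$ converges to an element of $\W$. Therefore:
$$-\epsilon\le F(H_\epsilon)-\phi(H_\epsilon)+L|n_\epsilon|-\frac{|n_\epsilon|^2}{2\epsilon}-\frac\epsilon2|\zeta_\epsilon|^2.$$
It follows that:
\begin{equation}\label{loc}
|n_\epsilon|\le C\epsilon,\qquad|\zeta_\epsilon|\le C,\qquad H_\epsilon\to H_0\ \mbox{ as }\epsilon\to0.
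\end{equation}
In particular, for small $\epsilon$ the maximum is interior.

\smallskip
{\bf 3.} We apply Lemma \ref{basic} (i) to $\delta r\Psi_j$. The gradients $Q=(q_i)$ satisfy $|q_i|\le L$. They are as in step 1, with $\xi=\delta\nabla\phi(\hat H)$ and $\vartheta=\epsilon\delta r\zeta/T$. By (\ref{algebra}), the coordinates of $X(\tau)\doteq X+\tau TQ$ are:
\begin{equation}\label{motion}
\hat H+\tau J\nabla\phi(\hat H),\qquad n+\tau\epsilon\zeta,\qquad\zeta+\tau q_0.
\end{equation}
The function $G_j(\tau)=\frac1{\delta r}\sum_ic_iu_j(x_i+\tau Tq_i)$ satisfies:
\begin{equation}\label{IG}
\I[G_j]\ge-C\frac{T^{2s}}{\delta r}\ge-Cr^{2s-1-3\alpha}\to0.
\end{equation}

We need an integrable upper bound for the integrand. By maximality, (\ref{loc}) and (\ref{motion}):
$$G_j(\tau)+G_j(-\tau)-2G_j(0)\le C\tau^2\qquad\mbox{for }\tau\le c.$$
For $|\tau|\le cr^{\alpha-1/2}$ we have $|z(X(\tau))-\bar x_j|\le\frac12\sqrt r$. There, (\ref{close}) and Lemma \ref{camp} (i) give $|G_j(\tau)|\le C(1+|\tau|)^{1+\alpha}$. For larger $|\tau|$ we have $1/\delta\le r^{-\alpha}\le C|\tau|^{3\alpha}$, and the Lipschitz bound gives $|G_j(\tau)|\le C|\tau|/\delta\le C|\tau|^{1+3\alpha}$. So the integrand in (\ref{IG}) is at most $C\min\{\tau^2,\tau^{1+3\alpha}\}$, which is $\mu_s$-integrable.

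For fixed $\tau$, the ratio $|z(X(\tau))-\bar x_j|/T$ is bounded in $j$. By the definition of $F$, and since $\Psi_j(X)\ge-\epsilon$:
$$\limsup_{j\to\infty}G_j(\tau)\le F\big(H_\epsilon+\tau J\nabla\phi(H_\epsilon)\big)+C\epsilon(1+|\tau|),
\qquad\liminf_{j\to\infty}G_j(0)\ge\phi(H_\epsilon)-\epsilon.$$
We conclude by Fatou's lemma in (\ref{IG}), letting first $j\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{corollary}\label{affine}
All functions in $\W$ are affine, provided that one of the following holds:
\begin{enumerate}[leftmargin=8mm]
\item[(i)] there is $C$ such that $E_w(0,\rho)\le C\rho^\alpha$ for all $w\in\W$ and $\rho>0$;
\item[(ii)] every $w\in\W$ is the sum of a linear function and a function of $y_N$ alone.
\end{enumerate}
\end{corollary}
\begin{proof}
It suffices to show that $F\le0$ for one of the two differences. Indeed, the same then holds for the sequence $-u_j$. By translation invariance, all second differences of each $w\in\W$ vanish.

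In case (i) we use three points. Then $F(h)\le4C|h|^\alpha$. Suppose that $F$ is positive somewhere. Since $\beta>\alpha$, for small $\epsilon>0$ and $\phi(h)=\epsilon|h|^\beta$ the function $F-\phi$ attains a positive global maximum at some $h_0\ne0$. Here $J\nabla\phi(h_0)=\lambda h_0$ with $\lambda>0$. Theorem \ref{th_sub} and Lemma \ref{beta} give the contradiction:
$$0\le\LL_{\lambda h_0}F(h_0)\le\LL_{\lambda h_0}\phi(h_0)=\phi(h_0)\lambda^{2s}\,\I\big[\,|1+\tau|^\beta\big]<0.$$

In case (ii) we use four points. Then $F$ depends only on the last components of the two increments, which we again call $h,k\in\R$. It is symmetric and vanishes when $hk=0$. By Lemma \ref{camp} (iii):
$$F(h,k)-\epsilon|h||k|^\beta\le C|h|^\alpha-|h|\big(\epsilon|k|^\beta-C|k|^\alpha\big)\qquad\mbox{for }|h|\le|k|.$$
The supremum over $h$ of the right hand side tends to $0$ as $|k|\to\infty$. So, if $F$ is positive somewhere and $\epsilon$ is small, the function:
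$$F(h,k)-\epsilon\min\big\{|h||k|^\beta,\ |k||h|^\beta\big\}$$
attains a positive global maximum at some $(h_0,k_0)$ with $0<|h_0|\le|k_0|$. The same point is then a global maximum of $F-\phi$, where $\phi=\epsilon|h||k|^\beta$.

Put $\lambda=\phi(h_0,k_0)/(h_0k_0)\ne0$. Then $J\nabla\phi(h_0,k_0)=\lambda(\beta h_0,k_0)$, and:
$$0\le\LL_{J\nabla\phi}\,\phi(h_0,k_0)=\phi(h_0,k_0)|\lambda|^{2s}\,\I\big[\,|1+\beta\tau|\,|1+\tau|^\beta\big]<0.$$
This is again a contradiction.
\end{proof}

\section{The gradient estimate in the plane}\label{sec_plane}

Let $N=2$. We first treat solutions that are close to a nonconstant linear function.

\begin{proposition}\label{flat}
Given $L,M\ge1$ and $a\in\R^2\setminus\{0\}$, there is $\epsilon_0>0$ with the following property. Let $u$ be $L$-Lipschitz on $\R^2$, with $|\Ds u|\le M$ and $|u-\langle a,\cdot\rangle|\le\epsilon_0$ in $B_2$. Then $E_u(0,r)\le r^{1+\alpha}$ for all $r\in(0,1]$.
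\end{proposition}
\begin{proof}
{\bf 1.} Rotate so that $a$ is parallel to $e_1$. Suppose that the conclusion fails for functions $u_j$ with $\epsilon_j\doteq\sup_{B_2}|u_j-\langle a,\cdot\rangle|\to0$. Let $\eta_j\ge0$ be the least number such that:
\begin{equation}\label{eta}
E_{u_j}(x,r)\le r^{1+\alpha}+\big(\eta_j+|x|^4\big)r^\alpha\qquad\mbox{for all }x\in B_1,\ r\in(0,1].
\end{equation}
Then $\eta_j\le L$, and $\eta_j>0$ because the conclusion fails. Choose $(\bar x_j,r_j)$ that violates (\ref{eta}) with $\eta_j/2$ in place of $\eta_j$. Define $\delta_j$ so that $\delta_jr_j$ is the right hand side of (\ref{eta}) at $(\bar x_j,r_j)$. Then:
\begin{equation}\label{nondeg}
\tfrac12\delta_jr_j\le E_{u_j}(\bar x_j,r_j)\le\min\{\epsilon_j,Lr_j\}\le\epsilon_j^{1-\alpha}(Lr_j)^\alpha.
\end{equation}
This gives $r_j\to0$, $\bar x_j\to0$ and $r_j^\alpha\le\delta_j\le2L$.

Put $\theta_j=r_j^\alpha/\delta_j\le1$. If $|z-\bar x_j|\le\sqrt{r_j}$, then $|z|^4\le8|\bar x_j|^4+8r_j^2$. We use (\ref{eta}) for radii up to $1$ and the Lipschitz bound for larger radii, and obtain:
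\begin{equation}\label{theta}
E_{u_j}(z,\rho r_j)\le C\delta_jr_j\big(\rho^\alpha+\theta_j\rho^{1+\alpha}\big)\qquad\mbox{for all }|z-\bar x_j|\le\sqrt{r_j},\ \rho>0.
\end{equation}
So (\ref{hyp}) holds. Pass to a subsequence with $\theta_j\to\theta$, and form the family $\W$. By (\ref{nondeg}), it contains a function with $E_w(0,1)\ge\frac12$. If $\theta=0$, this contradicts Corollary \ref{affine} (i).

\smallskip
{\bf 2.} Assume now that $\theta>0$. Then $\delta_j\to0$, and (\ref{theta}) gives $E_{u_j}(z,r)\le Cr^{1+\alpha}$ for all $r\ge r_j$. By (\ref{slopes}):
$$|a_{u_j}(z,r_j)-a|\le Cr^\alpha+\frac{2\epsilon_j}{r}\qquad\mbox{for all }r\in[r_j,1].$$
Let $w=\lim w_j^{z_j}\in\W$. The last estimate shows that $a_j\doteq a_{u_j}(z_j,r_j)\to a$. A test $\phi$ for $w_j^{z_j}$ gives a test for $u_j$ with gradient $q=a_j+\delta_j\nabla\phi$, and $\LL_qw_j^{z_j}=\delta_j^{-1}r_j^{2s-1}\LL_qu_j$ at the corresponding points. Since $\delta_j^{-1}r_j^{2s-1}\to0$, Lemma \ref{basic} (iii) shows that $w$ solves the linear equation $\LL_{e_1}w=0$ in the viscosity sense.

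For each $t\in\R$, the functions $w(y_1,t+\lambda y_2)$ solve the same equation. Letting $\lambda\to0$, we see that $w(\cdot,t)$ is a viscosity solution of the fractional Laplace equation on $\R$. By comparison with its Poisson integrals over intervals, it is a classical $s$-harmonic function. An $s$-harmonic function on the whole space, with growth of order less than $2s$, is affine \cite{Fall}. So $w(\cdot,t)$ is affine, and by Lemma \ref{camp} (ii) its slope does not depend on $t$. Hence Corollary \ref{affine} (ii) applies, and we again have a contradiction.
\end{proof}

To reach the flat regime we select a scale by a growth condition, as in the blow-up method of Serra \cite{Serra}.

\begin{proof}[Proof of Theorem \ref{th_main} (i)]
{\bf 1.} Suppose that (\ref{decay}) fails for every $C$ and $\gamma$. Then there are $u_j\in\U_s$ with $u_j(0)=0$, and radii $\rho_j$, such that:
\begin{equation}\label{fail}
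E_{u_j}(0,\rho_j)>j\rho_j^{1+1/j}.
\end{equation}
Let $r_j\ge\rho_j$ be the largest $r$ with $\sup_{B_r}|u_j|\ge jr^{1+1/j}$. Equality holds at $r_j$, and $r_j\le j^{-j}$ by the Lipschitz bound. The functions $v_j=u_j(r_j\cdot)/(jr_j^{1+1/j})$ satisfy $v_j(0)=0$ and:
$$\sup_{B_1}|v_j|=1,\qquad|v_j(x)|\le\max\{1,|x|\}^{1+1/j},\qquad
|\Ds v_j|\le r_j^{2s-1-1/j}\ \mbox{ in }B_{1/r_j}.$$
By Corollary \ref{cor_lip} and Lemma \ref{basic} (iii), a subsequence converges locally uniformly to a nonconstant $v$, with $\Ds v=0$ in $\R^2$ and $\|v\|_1\le1$. Corollary \ref{cor_lip}, applied to $v(R\,\cdot)/R$, shows that $v$ is globally Lipschitz. By Corollary \ref{linear}, $v(R\,\cdot)/R\to\langle a,\cdot\rangle$ along a sequence $R\to\infty$, where $|a|=\Lip(v)>0$.

\smallskip
{\bf 2.} For fixed $R\ge1$ and large $j$, the function $V=v_j(R\,\cdot)/R$ satisfies $\|V\|_{s+1/2}\le2$ and $|\Ds V|\le1$ in $B_6$. Let $\tilde V$ be its composition with the projection onto $\bar B_3$. By Corollary \ref{cor_lip} and Lemma \ref{basic} (ii), $\tilde V$ is $L$-Lipschitz and $|\Ds\tilde V|\le M$ in $B_2$, where $L$ and $M$ depend only on $s$.

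Take $\epsilon_0$ from Proposition \ref{flat} for these $L,M,a$. Fix $R$ so that $v(R\,\cdot)/R$ is within $\epsilon_0/2$ of $\langle a,\cdot\rangle$ in $B_2$. For large $j$ the proposition applies to $\tilde V$, and gives $E_{v_j}(0,\rho)\le\rho^{1+\alpha}$ for all $\rho\le1$. Once $1/j\le\alpha$, we get:
$$E_{u_j}(0,\rho_j)\le jr_j^{1+1/j}\Big(\frac{\rho_j}{r_j}\Big)^{1+\alpha}\le j\rho_j^{1+1/j}.$$
This contradicts (\ref{fail}), and the theorem follows by Remark \ref{reduction}.
\end{proof}

\section{The gradient estimate in higher dimensions}\label{sec_high}

For $N\ge3$, the limits in the proof of Proposition \ref{flat} depend on several variables, and Corollary \ref{affine} (ii) does not apply. When $s$ is close to $1$, we use the following result instead. Its equation was introduced by Evans and Savin \cite{ESa}.

\begin{theorem}[{\cite[Section 3, Liouville Theorem]{OAI}}]\label{th_oai}
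Let $v\in C(\R^N\times\R)$ be a viscosity solution of:
\begin{equation}\label{limit}
\big\langle\nabla^2v\,(\nabla_yv,1),\,(\nabla_yv,1)\big\rangle=0.
\end{equation}
Assume there is $C_0$ such that for every $(y,t)$ and $R>0$, some $p\in\R^N$ and $q\in\R$ satisfy:
$$\big|v(y+h,t+\tau)-v(y,t)-\langle p,h\rangle-q\tau\big|\le C_0R\qquad\mbox{for }|\tau|\le R,\ |h-\tau p|\le R.$$
Then $v$ is affine.
\end{theorem}

We call $(p,q)$ a {\em $\lambda$-fit} for $v$ at $(y,t)$ with radius $\rho$, if:
$$\big|v(y+h,t+\tau)-v(y,t)-\langle p,h\rangle-q\tau\big|\le\lambda\rho\qquad\mbox{for }|\tau|\le\rho/\lambda,\ |h-\tau p|\le\rho.$$
These fits, and the selection in step 1 below, are adapted from \cite{OAI}. A function $u\in\U_s$ is regarded as independent of $t$. Then $(0,0)$ is a $\lambda$-fit for $u$ whenever $\lambda\ge1$.

Let $(p,q)$ be a $\lambda$-fit with radius $\rho$. Let $(p',q')$ be a $\lambda'$-fit with radius $2\rho$ at the same point, where $\lambda\le\lambda'\le2\lambda$. Comparing them first at $\tau=0$, and then at $\tau=\rho/(5\lambda)$ and $h=\tau p$, gives:
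\begin{equation}\label{fits}
|p-p'|\le5\lambda,\qquad|q-q'|\le25\lambda^2+5\lambda|p|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th_main} (ii)]
{\bf 1.} Put $d(x)=1-|x|$. We claim that the following holds for some integer $j\ge10$. If $s\ge1-1/j$, $u\in\U_s$, $x\in B_1$ and $r>0$, then $u$ has a $\delta$-fit at $x$ with radius $r$, for every $\delta\ge j(r/d(x))^{1/j}$. Taking $x=0$ and $\tau=0$ then gives (\ref{decay}) with $\gamma=1/j$.

Suppose that the claim fails for each $j$, with some $s_j$ and $u_j$. Call $(x,r,\delta)$ {\em bad} if $u_j$ has no $\delta$-fit at $x\in B_1$ with radius $r$. This forces $\delta<1$. Let $\sigma_j$ be the ratio $r/d(x)$ of a triple that violates the claim. Then:
$$S_j\doteq\sup_{(x,r,\delta)\ \mathrm{bad}}\ \frac{\delta}{\max\{r/d(x),\sigma_j\}^{1/j}}\in[j,\infty).$$
Choose a bad $(x_j,r_j,\delta_j)$ whose quotient exceeds $S_j/2$, and put $R_j=d(x_j)/r_j$. Since $1>\delta_j>\frac j2R_j^{-1/j}$, we have $R_j\to\infty$ and $R_j\delta_j\to\infty$. By the definition of $S_j$:
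\begin{equation}\label{good}
(x,\rho r_j,\lambda\delta_j)\ \mbox{ is not bad, if }\ |x-x_j|\le\tfrac12d(x_j)\ \mbox{ and }\ \lambda\ge4\max\{1,\rho\}^{1/j}.
\end{equation}

\smallskip
{\bf 2.} Let $(p_j,q_j)$ be a $4\delta_j$-fit for $u_j$ at $x_j$ with radius $r_j$. Then $|p_j|\le5$. With $T_j=r_j/\delta_j$, define:
$$X=x_j+r_jy+T_jt\,p_j,\qquad
v_j(y,t)=\frac{u_j(X)-u_j(x_j)-\langle p_j,X-x_j\rangle-q_jT_jt}{\delta_jr_j}.$$
Substitution shows that $(p,q)$ is a $\lambda$-fit for $v_j$ at $(y,t)$ with radius $\rho$, if and only if:
$$\big(p_j+\delta_jp,\ q_j-\delta_j\langle p_j,p\rangle+\delta_j^2q\big)$$
is a $\lambda\delta_j$-fit for $u_j$ at $X$ with radius $\rho r_j$. In particular, $(0,0)$ is a $4$-fit for $v_j$ at the origin with radius $1$, and there is no $1$-fit there.

On the ball $|(y,t)|\le R_j\delta_j/12$ we have $|X-x_j|\le\frac12d(x_j)$. So (\ref{good}) provides fits for $v_j$ with all radii, at all points of this ball. An upper test $\phi$ for $v_j$ in this ball gives an upper test for $u_j$ at $X$. Its gradient is $P=p_j+\delta_j\nabla_y\phi$, and $|P|\le1$. Hence, for the operators of order $2s_j$:
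\begin{equation}\label{eqv}
\LL_{(\nabla_y\phi,1)}v_j(y,t)=\frac{T_j^{2s_j}}{\delta_jr_j}\LL_Pu_j(X)\ge-r_j^{2s_j-1}\delta_j^{-3}\ge-R_j^{-1/2}.
\end{equation}
Lower tests satisfy the symmetric inequality.

\smallskip
{\bf 3.} Apply (\ref{fits}) at the origin, with $\rho=2^k\ge1$ and $\lambda=4\rho^{1/10}$. The fit with radius $\rho$ has $|p|\le C\rho^{1/10}$ and $|q|\le C\rho^{1/5}$. Its domain thus contains a ball of radius $c\rho^{9/10}$, on which $|v_j|\le C\rho^{11/10}$. Consequently:
\begin{equation}\label{growth}
\|v_j\|_{11/9}\le C.
\end{equation}

On any compact set, (\ref{growth}) bounds the coefficients of the $4$-fits with radius $1$. By (\ref{fits}), the $4$-fits with radius $2^{-k}$, $k\ge1$, have $|p|\le Ck$ and $|q|\le Ck^2$. So $v_j$ oscillates by at most $Ck2^{-k}$ on balls of radius $c2^{-k}/k$. Hence a subsequence converges locally uniformly to a continuous $v$.

For a fixed centre and radius, $v_j$ has a $5$-fit when $j$ is large, and its coefficients are bounded by (\ref{growth}). These fits pass to the limit. So $v$ satisfies the approximation hypothesis of Theorem \ref{th_oai} with $C_0=25$.

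\smallskip
{\bf 4.} Let $\phi$ be a strict upper test for $v$, and use it in (\ref{eqv}) at nearby points. For a small fixed $\tau_0$, the integrand on $(0,\tau_0)$ is at most that of $\phi$. By (\ref{growth}), the integral over $(\tau_0,\infty)$ is $O(1-s_j)$. By (\ref{mu}), the measures $\tau^2\,\mathrm{d}\mu_{s_j}$ on $[0,\tau_0]$ converge to the Dirac mass at $0$. In the limit we get $\langle\nabla^2\phi\,(\nabla_y\phi,1),(\nabla_y\phi,1)\rangle\ge0$. Lower tests are treated in the same way, so $v$ solves (\ref{limit}).

By Theorem \ref{th_oai}, $v$ is affine. For large $j$, its coefficients form a $1$-fit for $v_j$ at the origin with radius $1$. This contradicts step 2.
\end{proof}

\begin{remark}\label{rem_growth}
By Lemma \ref{basic} (ii), Theorem \ref{th_main} holds with $\|u\|_\sigma$ in place of $\sup|u|$, for any $\sigma<2s$. The exponent $\gamma$ is the same, and $C$ now depends also on $s$ and $\sigma$. Apply this to $R^{-\sigma}u(R\,\cdot)$ and let $R\to\infty$. It follows that, in both cases of the theorem, entire solutions of $\Ds u=0$ with growth of order $\sigma<\min\{1+\gamma,2s\}$ are affine.
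\end{remark}

\appendix
\section{An explicit solution and the upper bound on the exponent}\label{app}

\begin{proposition}
Let $N\ge2$ and $\kappa=\frac{4s}{2s+1}$. The function $u(x)=|x_1|^\kappa-|x_2|^\kappa$ satisfies $\Ds u=0$ in $\R^N$. Consequently, $\gamma\le\frac{2s-1}{2s+1}$ in Theorem \ref{th_main}.
\end{proposition}
\begin{proof}
We have $1<\kappa<2s$, so $u$ is $C^1$ and admissible. Let $g(t)=|t|^\kappa$. For $t\ne0$:
$$\I\big[\tau\mapsto g(t+\tau g'(t))\big]=\kappa^{2s}|t|^{\kappa+2s(\kappa-2)}\,\I\big[\,|1+\tau|^\kappa\big].$$
The exponent of $|t|$ is zero, so this is a constant $c$, and $c>0$ by convexity. Every test has gradient $\nabla u$. Where $x_1x_2\ne0$, we get $\LL_{\nabla u}u=c-c=0$.

Since $\kappa<2$, there is no lower test where $x_2=0$, and no upper test where $x_1=0$. Where $x_2=0\ne x_1$ we have $\LL_{\nabla u}u=c>0$. Where $x_1=0\ne x_2$ we have $\LL_{\nabla u}u=-c<0$. So $u$ is a solution. The best H\"older exponent of $\nabla u$ is $\kappa-1=\frac{2s-1}{2s+1}$, and Remark \ref{rem_growth} gives the bound on $\gamma$.
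\end{proof}

\end{document}
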